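\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsfonts,amsmath}
\usepackage[colorlinks=true,linkcolor=cyan,citecolor=magenta]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\SL}{\mathsf{SL}}
\newcommand{\GL}{\mathsf{GL}}
\newcommand{\SO}{\mathsf{SO}}
\newcommand{\SU}{\mathsf{SU}}
\newcommand{\Symp}{\mathsf{Sp}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fz}{\mathfrak{z}}

\title[Robustly quasi-isometric free and surface groups]{Robustly quasi-isometric free and surface groups which are not limits of Anosov representations}
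\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\frenchspacing

\begin{abstract}
For every non-abelian free group of finite rank, and for the fundamental group of every closed orientable hyperbolic surface, we construct a non-empty open set of Zariski dense quasi-isometric embeddings in $\SO_0(5,2)$ containing no Anosov representation. This gives a negative answer to a problem of Carvajales--Lessa--Potrie which goes back to Bochi--Potrie--Sambarino. We also obtain free examples in most orthogonal, unitary and symplectic real groups, and in the isometry groups of all but finitely many irreducible symmetric spaces of higher rank. Finally, we obtain torsion-free hyperbolic examples in $\SL_m(\CC)$, $m\geq 6$, and in $\SL_m(\R)$, $m\geq 12$.
\end{abstract}

\maketitle

\section{Introduction}

Anosov representations, due to Labourie \cite{Lab} and Guichard--Wienhard \cite{GW}, play in higher rank the role that convex cocompact representations play in rank one. They are quasi-isometric embeddings, and they remain Anosov after a small deformation.

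Call a representation $\rho:\Gamma\to G$ a {\em robust quasi-isometric embedding} if it lies in the interior of the set of quasi-isometric embeddings in $\Hom(\Gamma,G)$. If $\Gamma$ is torsion-free, all representations near such a $\rho$ are discrete and faithful. For non-rigid Kleinian groups, Sullivan \cite{Sul} proved that robust faithfulness forces convex cocompactness. Bochi--Potrie--Sambarino \cite[\S 4.4]{BPS}, Potrie \cite[Q.5]{Pot} and Kassel \cite[\S 8]{Kas} asked whether robustness characterizes Anosov representations in the same way.

For general hyperbolic groups it does not. A robustly discrete and faithful Coxeter group which is not Anosov appears in \cite[Ex. 8.5]{DGKLM}. Let $\K=\R$ or $\CC$. Tsouvalas \cite{T24} found open sets of Zariski dense, non-Anosov quasi-isometric embeddings of free products of uniform lattices of $\Symp(n,1)$ in $\SL_m(\K)$ for all large $m$, and for $m\geq 30$ when $\K=\CC$. In \cite{T26} he gave open sets of non-Anosov quasi-isometric embeddings of virtually free groups in $\GL_m(\K)$, $m\geq 3$, and of free groups over non-Archimedean fields. His examples over $\R$ and $\CC$ depend on a locally rigid subgroup, either a superrigid lattice or a finite group. Free groups have no such subgroups, and the following problem is listed as open in \cite{T26}.

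\begin{question}\label{question}\textup{(Carvajales--Lessa--Potrie \cite[Problem 1]{CLP})} Let $\Gamma$ be a non-abelian free group of finite rank and $G$ a connected semisimple Lie group. Must a robust quasi-isometric embedding of $\Gamma$ in $G$ be Anosov?\end{question}

\noindent The same question for closed surface groups is also raised in \cite{CLP}. That paper gives positive answers for products of copies of $\SL_2(\R)$ and $\SL_2(\CC)$, and for a class of reducible representations in $\SL_3(\R)$.

We show that the answer is negative, both for free groups and for surface groups. Denote by $F_r$ the free group of rank $r$.

\begin{theorem}\label{free} Let $G$ be one of the following groups:

\noindent \textup{(a)} $\Symp_{2n}(\R)$ with $n\geq 5$, or $\SO_0(p,q)$, where either $p\geq 5$ is odd and $q\geq 2$ is even, or $p\geq 6$ and $q\geq 4$ are even, or $p,q\geq 5$ are odd and $p+q\geq 14$;

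\noindent \textup{(b)} $\SU(p,q)$ or $\Symp(p,q)$ with $p\geq 3$, $q\geq 2$; $\SO^{\ast}(2n)$ with $n\geq 5$; $\SO_0(p,3)$ with $p\geq 8$ even.

\noindent Let $r\geq 2$ in case \textup{(a)}, and let $r$ be sufficiently large in case \textup{(b)}. There is a non-empty open set $\Omega\subset \Hom(F_r,G)$ such that:

\noindent \textup{(i)} $\Omega$ consists of quasi-isometric embeddings.\\
\noindent \textup{(ii)} No representation in $\Omega$ is Anosov, with respect to any proper parabolic subgroup.\\
\noindent \textup{(iii)} The representations in $\Omega$ are Zariski dense and are not locally rigid.\end{theorem}

The list contains all the groups $\SO_0(p,q)$, $\SU(p,q)$, $\Symp(p,q)$, $\Symp_{2n}(\R)$, $\SO^{\ast}(2n)$ of real rank at least $6$. It also contains groups of rank two, such as $\SO_0(5,2)$.

\begin{theorem}\label{surface} Let $S$ be a closed orientable surface of genus at least $2$. There is a non-empty open set $\Omega\subset \Hom(\pi_1(S),\SO_0(5,2))$ satisfying \textup{(i), (ii)} and \textup{(iii)}.\end{theorem}

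Thus the higher rank analogue of Sullivan's theorem already fails for $F_2$ and for surface groups. If the target is allowed to be disconnected, free examples exist almost always. For such a target, the terms Anosov and Zariski dense refer to the identity component.

\begin{theorem}\label{isom} For all but finitely many irreducible symmetric spaces $\mathsf{X}$ of non-compact type and rank at least $2$ \textup{(}up to scaling\textup{)}, and all $r$ sufficiently large depending on $\mathsf{X}$, there is a non-empty open set $\Omega\subset \Hom(F_r,\operatorname{Isom}(\mathsf{X}))$ satisfying \textup{(i), (ii)} and \textup{(iii)}. This holds for $\SL_m(\CC)/\SU(m)$ when $m\geq 3$, and for $\SL_m(\R)/\SO(m)$ when $m\geq 9$.\end{theorem}

In the groups $\SL_m(\K)$ themselves, we lower the dimensions of the torsion-free examples of \cite{T24}.

\begin{theorem}\label{linear} There is a torsion-free uniform lattice $\Delta<\SL_2(\CC)$ with the following property. Let $m\geq 6$ if $\K=\CC$ and $m\geq 12$ if $\K=\R$. For all sufficiently large $r$ there is a non-empty open set $\Omega\subset \Hom(\Delta\ast F_r,\SL_m(\K))$ satisfying \textup{(i), (ii)} and \textup{(iii)}.\end{theorem}

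We do not decide Question \ref{question} for the particular targets $\SL_m(\R)$ and $\SL_m(\CC)$, $m\geq 3$.

In Theorems \ref{free}--\ref{isom}, a compact torus takes the place of the rigid subgroup. Suppose that $a\in \SO_0(5,2)$ has distinct eigenvalues $e^{\pm s},e^{\pm i\varphi},e^{\pm i\psi},1$, with $s>0$. All nearby elements have a spectrum of the same shape, so none of them is proximal on isotropic planes. However, there is an isotropic plane with a basis $y_1,y_2$ such that
$$\det\big(\langle y_i,a^ny_j\rangle\big)_{i,j}=e^{ns}+e^{-ns}-2+(1-\cos n\varphi)(1-\cos n\psi).$$
Whatever the angles are, the non-trivial powers of $a$ move this plane to planes uniformly transverse to it. This is enough to play ping-pong with $a$, robustly.

The scheme of combining a non-Anosov free factor with strongly proximal elements is taken from \cite{CLP,T24,T26}; see also \cite{TW} for general estimates on free products. The surface groups are deformations of a reducible representation similar to those studied by Barbot \cite{Bar} and Lahn \cite{Lahn}. We control the deformation through the image of a single closed curve, in the spirit of Weisman's peripheral stability \cite{Wei}.

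\section{Background}

Throughout, $G$ is a Lie group with finitely many components, whose identity component $G^{\circ}$ is simple, non-compact and has finite center. Its Lie algebra is $\fg$, and for $g\in G$ we put $\fz(g):=\ker(\Ad(g)-1)\subset\fg$. Fix a closed Weyl chamber $\mathfrak{a}^{+}$ and a Cartan projection $\mu:G^{\circ}\to\mathfrak{a}^{+}$. Let $\lambda(g)=\lim_n\mu(g^n)/n$ be the Jordan projection. Recall that $\mu(g_1gg_2)-\mu(g)$ is bounded, uniformly in $g$, when $g_1,g_2$ range over a compact set.

\subsection{Anosov representations and growth of norms} Let $\Gamma$ be a hyperbolic group with a word length $|\cdot|$. A representation $\rho:\Gamma\to G$ is a {\em quasi-isometric embedding} if its orbit maps in the symmetric space of $G^\circ$ are. This is the case if, for some linear representation $\tau$ of $G$ and some $c,\kappa>0$, we have $\|\tau\rho(\gamma)\|\geq ce^{\kappa|\gamma|}$ for all $\gamma\in\Gamma$. We use the characterization of Anosov representations from \cite{KLP,BPS} as a definition.

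\begin{definition} Let $\alpha$ be a simple restricted root. A representation $\rho:\Gamma\to G$ is {\em $\alpha$-Anosov} if there are $\varepsilon,C>0$ with $\alpha(\mu(\rho(\gamma)))\geq \varepsilon|\gamma|-C$ for all $\gamma\in\rho^{-1}(G^{\circ})$. It is {\em Anosov} if it is $\alpha$-Anosov for some $\alpha$.\end{definition}

In particular, $\rho$ is not $\alpha$-Anosov if $\alpha(\lambda(\rho(\gamma)))=0$ for some $\gamma\in\rho^{-1}(G^\circ)$ of infinite order.

Our lower bounds on norms all come from the following elementary form of ping-pong. For a vector $v$ and a linear form $f$, we write $v\otimes f$ for the map $y\mapsto f(y)v$.

\begin{lemma}\label{product} Let $V$ be a Euclidean space and $0<c\leq 1$. Let $v_1,\ldots,v_{n+1}\in V$ and $f_0,\ldots,f_n\in V^{\ast}$ have norm $1$. Suppose that $A_1,\ldots,A_n,N_0,\ldots,N_n\in \operatorname{End}(V)$ satisfy
$$\|A_i-v_i\otimes f_i\|\leq c^2/6,\qquad \|N_i\|\leq 1,\qquad |f_i(N_iv_{i+1})|\geq c.$$
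Then $\|N_0A_1N_1\cdots A_nN_n\|\geq (c/2)^{n+1}$.\end{lemma}

\begin{proof} Suppose $\|y-v_{i+1}\|\leq c/2$. Then $|f_i(N_iy)|\geq c/2$ and, if $i\geq 1$, $\|A_iN_iy-f_i(N_iy)v_i\|\leq c^2/4$. Hence $A_iN_iy=f_i(N_iy)y'$ with $\|y'-v_i\|\leq c/2$. Start from $y=v_{n+1}$, apply this for $i=n,\ldots,1$, and then apply $f_0\circ N_0$.\end{proof}

\section{Quasi-isometrically embedded free products}

In this section $G$ is a closed subgroup of $\GL(U)$, where $U$ is a real Euclidean space. Call a non-zero element $Z\in\fg$ {\em admissible} if it is diagonalizable on $U$ with eigenvalues in $\{1,0,-1\}$ and is conjugate to $-Z$ under $G^{\circ}$. Fix such a $Z$, with eigenspaces $U_{+},U_0,U_{-}$, and choose $\mathfrak{a}^{+}$ so that it contains $Z$. Let $L$ be the centralizer of $Z$ in $G^{\circ}$. Put $k:=\dim U_{\pm}$ and let $\tau$ be the representation of $G$ on $\wedge^kU$.

Consider the flags $x_{\pm}:=(U_{\pm},U_{\pm}\oplus U_0)$ and their common $G^{\circ}$-orbit $\mathcal{F}$. For $x=(W,W')\in\mathcal{F}$, let $v_x$ be a unit vector in $\wedge^kW$, and let $f_x$ be a unit linear form on $\wedge^kU$ which factors through $\wedge^k(U/W')$. Both are unique up to sign. Two flags $x,x'$ are {\em transverse} if $f_x(v_{x'})\neq 0$ and $f_{x'}(v_x)\neq 0$. The flags $x_+,x_-$ are transverse. So, by analyticity, for any $x,x'\in\mathcal{F}$ the set of $g\in G^{\circ}$ with $gx$ transverse to $x'$ is open and dense.

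\begin{definition}\label{transverse} Let $H$ be a hyperbolic group. A representation $\sigma:H\to G$ is {\em stably transverse} for $Z$ if there are $0<c\leq 1$ and $\kappa>0$ such that, for all $\sigma'$ near $\sigma$ and all $h\in H\smallsetminus\{1\}$,
\begin{equation}\label{star}\big|f_{x_+}(\tau\sigma'(h)v_{x_+})\big|\geq c\|\tau\sigma'(h)\|,\qquad \|\tau\sigma'(h)\|\geq ce^{\kappa|h|}.\end{equation}\end{definition}

For any endomorphism $B$, a change of size $\epsilon$ in the unit vectors $f,v$ changes $f(Bv)$ by $O(\epsilon)\|B\|$. This has two consequences. First, after halving $c$, the first inequality in (\ref{star}) holds for $f_x$ and $v_{x'}$, for all $x,x'$ in a neighbourhood of $x_+$. Second, it suffices to check (\ref{star}) after conjugating each $\sigma'$ by an element of $G^\circ$ which tends to $1$ as $\sigma'\to\sigma$.

\begin{theorem}\label{combination} Let $\sigma:H\to G$ be stably transverse for $Z$. Let $m_1,\ldots,m_r\in L$ and let $\mathcal{N}$ be a neighbourhood of $1$ in $G^{\circ}$. There are $g\in G^{\circ}$ and $u_1,\ldots,u_r\in\mathcal{N}$ such that, for all large $t$, the representation $\rho_t$ of $H\ast F_r=H\ast\langle b_1,\ldots,b_r\rangle$ given by
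$$\rho_t|_H=\sigma,\qquad \rho_t(b_i)=(gu_i)\,e^{tZ}m_i\,(gu_i)^{-1}$$
is a robust quasi-isometric embedding.\end{theorem}

\begin{proof} {\em Step 1. Choice of the fixed flags.} Let $\mathcal{O}\subset\mathcal{F}$ be an open neighbourhood of $x_+$ as in the preceding paragraph. Choose $u\in G^{\circ}$ so that $ux_+$ and $ux_-$ are transverse to $x_-$. Then $e^{sZ}ux_{\pm}\to x_+$ as $s\to\infty$. So for large $s$, the element $g:=e^{sZ}u$ sends $x_+$ and $x_-$ into $\mathcal{O}$. For generic $u_1,\ldots,u_r\in\mathcal{N}$ close to $1$, the $2r+1$ flags $x_+$, $gu_ix_{\pm}$ lie in $\mathcal{O}$ and are pairwise transverse.

Write $x(b_i^{\pm1}):=gu_ix_{\pm}$. There is $0<c_1\leq 1$ such that, for any two flags $x,x'$ among these $2r+1$, all $\sigma'$ near $\sigma$ and all $h\in H$,
\begin{equation}\label{junction}|f_x(\tau\sigma'(h)v_{x'})|\geq c_1\|\tau\sigma'(h)\|\quad\textup{unless } h=1 \textup{ and } x=x'.\end{equation}

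\noindent {\em Step 2. Growth of norms.} For each letter $b=b_i^{\pm1}$, the map $e^{-kt}\tau\rho_t(b)$ converges to a non-zero multiple of $v_{x(b)}\otimes f_{x(b^{-1})}$ as $t\to\infty$. So if $t$ is large, there are scalars $\Lambda_b$ with $|\Lambda_b|\geq 2e^{\kappa}/(cc_1)$ such that every $\rho$ near $\rho_t$ satisfies
$$\big\|\Lambda_b^{-1}\tau\rho(b)-v_{x(b)}\otimes f_{x(b^{-1})}\big\|\leq c_1^2/6.$$
Write a non-trivial element of $H\ast F_r$ as $\gamma=h_0s_1h_1\cdots s_nh_n$, where the $s_i$ are letters, $h_i\in H$, and $h_i\neq 1$ whenever $s_{i+1}=s_i^{-1}$. Apply Lemma \ref{product} with
$$A_i=\Lambda_{s_i}^{-1}\tau\rho(s_i),\quad N_i=\frac{\tau\rho(h_i)}{\|\tau\rho(h_i)\|},\quad v_i=v_{x(s_i)},\quad f_i=f_{x(s_i^{-1})},$$
and $f_0=f_{x_+}$, $v_{n+1}=v_{x_+}$. Its hypotheses hold by (\ref{junction}). We obtain
$$\|\tau\rho(\gamma)\|\geq \Big(\frac{c_1}{2}\Big)^{n+1}\prod_{i=1}^n|\Lambda_{s_i}|\prod_{i=0}^nce^{\kappa|h_i|}\geq \frac{cc_1}{2}e^{\kappa|\gamma|}.\qedhere$$\end{proof}

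We now choose the $m_i$ so as to rule out all the simple roots which vanish on $Z$. The proof is a covering argument, of the kind used for blenders in smooth dynamics \cite{BD,FNR}.

\begin{proposition}\label{covering} There are $m_1,\ldots,m_{r_0}\in L$ and a symmetric open neighbourhood $\mathcal{N}$ of $1$ in $G^{\circ}$ such that the following holds for all large $t$. If $\rho:F_{r_0}\to G^{\circ}$ satisfies $\rho(b_i)\in\mathcal{N}e^{tZ}m_i\mathcal{N}$ for all $i$, then $\rho$ is not $\beta$-Anosov for any simple root $\beta$ with $\beta(Z)=0$.\end{proposition}

\begin{proof} Let $N^{+}$ and $N^{-}$ be the unipotent subgroups corresponding to the positive and the negative eigenvalues of $\operatorname{ad}Z$. The product map $N^{-}\times L\times N^{+}\to G^{\circ}$ is open. Fix relatively compact open neighbourhoods $V^{\pm}\subset N^{\pm}$ and $B\subset L$ of $1$, and a left invariant Riemannian metric on $N^{-}$.

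If $m\in\overline{B}$, then $m'ym^{-1}\in B$ for all $m'$ near $m$ and $y$ near $1$ in $L$. By compactness, there are $m_1,\ldots,m_{r_0}\in L$ and a neighbourhood $B_0$ of $1$ in $L$ such that
\begin{equation}\label{cover}\textup{for every } m\in B \textup{ there is } i \textup{ with } mB_0m_i\subset B.\end{equation}
Choose $\mathcal{N}$ relatively compact with $\mathcal{N}^3\subset V^{-}B_0V^{+}$. For large $t$ we have $(e^{tZ}m_i)^{-1}V^{+}(e^{tZ}m_i)\subset\mathcal{N}$ for all $i$. Also for large $t$, the set $(e^{ntZ}m)V^{-}(e^{ntZ}m)^{-1}$ lies within distance $2^{-n}$ of $1$, for all $m\in B$ and $n\geq1$.

We construct positive words $\gamma_n$ of length $n$ such that
$$\rho(\gamma_n)=u\,x\,e^{ntZ}m\,z\,u',\qquad u,z,u'\in\mathcal{N},\quad m\in B,\quad x\in N^{-},\quad d(1,x)\leq 1-2^{1-n}.$$
By (\ref{cover}) some $m_i$ lies in $B$, and we take $\gamma_1=b_i$. Given $\gamma_n$, choose $i$ for $m$ as in (\ref{cover}) and set $\gamma_{n+1}=\gamma_nb_i$. Write $\rho(b_i)=u_1e^{tZ}m_iu_1'$ with $u_1,u_1'\in\mathcal{N}$, and $zu'u_1=x'yz'$ with $x'\in V^-$, $y\in B_0$, $z'\in V^+$. Then
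$$\rho(\gamma_{n+1})=u\,\big[x\,(e^{ntZ}m)x'(e^{ntZ}m)^{-1}\big]\,e^{(n+1)tZ}\,[mym_i]\,\big[(e^{tZ}m_i)^{-1}z'(e^{tZ}m_i)\big]\,u_1'$$
has the required form. Thus $\mu(\rho(\gamma_n))-ntZ$ is bounded. If $\beta(Z)=0$, then $\beta(\mu(\rho(\gamma_n)))$ is bounded although $|\gamma_n|=n$.\end{proof}

\begin{corollary}\label{criterion} Let $H$ be a torsion-free hyperbolic group and let $\sigma:H\to G$ be stably transverse for $Z$. Suppose that no representation near $\sigma$ is $\alpha$-Anosov for a simple root $\alpha$ with $\alpha(Z)\neq0$. Then, for all large $r$, some non-empty open subset of $\Hom(H\ast F_r,G)$ satisfies \textup{(i), (ii)} and \textup{(iii)}.\end{corollary}

\begin{proof} Let $r\geq\max\{r_0,2\}$. Take $\mathcal{N}$ and the $m_i$ from Proposition \ref{covering}, with $m_i=1$ for $i>r_0$, and apply Theorem \ref{combination}. Fix a large $t$. Every $\rho$ near $\rho_t$ is a quasi-isometric embedding and satisfies $g^{-1}\rho(b_i)g\in\mathcal{N}e^{tZ}m_i\mathcal{N}$. It is not $\alpha$-Anosov for any $\alpha$: restrict it to $H$ if $\alpha(Z)\neq0$, and to $F_{r_0}$ if $\alpha(Z)=0$. Lemma \ref{dense} gives (iii) on a smaller open set.\end{proof}

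\section{Proof of Theorem \ref{free}}\label{classical}

Let $G$ be as in Theorem \ref{free}. Its standard module $U$ is a vector space over $\D=\R$, $\CC$ or $\mathbb{H}$, with an invariant Hermitian or skew-Hermitian form. Let $\langle\cdot,\cdot\rangle$ be the real part of this form. We use the usual coordinates on $\mathfrak{a}^+$ and the usual numbering $\alpha_1,\alpha_2,\ldots$ of the simple roots. For $Y\in\fg$, let $J(Y)$ be the product of the moduli of those eigenvalues of $e^Y$, on the real vector space $U$, which have modulus greater than $1$.

\begin{proposition}\label{torus} There are a Cartan subalgebra $\fh\subset\fg$, a non-empty open set $O\subset\fh$, a totally isotropic subspace $W\subset U$ with $l:=\dim_{\D}W<\frac12\dim_{\D}U$, an integer $1\leq j<l$, and $c>0$ with the following properties. For $Y\in O$, exactly the first $j$ coordinates of $\lambda(e^Y)$ are non-zero, $J(Y)\geq2$, and
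$$|\Phi(e^{nY})|\geq cJ(Y)^{|n|}\quad\textup{for all integers } n\neq0.$$
Here $\Phi(g)$ is the determinant of the bilinear form $\langle\cdot,g\,\cdot\rangle$ in a fixed real basis of $W$.\end{proposition}

\begin{proof} {\em Step 1. The main construction.} Assume first that $G$ is neither $\SO_0(p,3)$ nor $\SO_0(p,q)$ with $p,q$ odd. The bounds on $p,q,n$ give an orthogonal decomposition
$$U=(E_{+}\oplus E_{-})\oplus E_1\oplus E_2\oplus E_3\oplus E',$$
where $E_{\pm}$ are totally isotropic, of the same dimension as $E_1$, and:
\begin{center}
\begin{tabular}{lll}
$G$ & $E_1$ & each of $E_2,E_3$\\ \hline
$\SO_0(p,q)$, $p$ odd, $q$ even & negative line & positive plane\\
$\SO_0(p,q)$, $p,q$ even & negative plane & positive plane\\
$\SU(p,q)$, $\Symp(p,q)$ & negative $\D$-line & positive $\D$-line\\
$\Symp_{2n}(\R)$ & symplectic plane & symplectic plane\\
$\SO^{\ast}(2n)$ & non-isotropic $\mathbb{H}$-line & non-isotropic $\mathbb{H}$-line
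\end{tabular}
\end{center}
Let $X\in\fg$ act by $\pm1$ on $E_{\pm}$ and by $0$ on the other summands. Let $T$ be a maximal compact torus in the subgroup of $G$ preserving all six summands. In the five rows, $\dim T+1$ equals $\frac{p+q-1}{2}$; $\frac{p+q}{2}$; $p+q-1$ or $p+q$; $n$; $n$. (In the orthogonal cases, both indices of inertia of $E'$ are even.) This is the absolute rank of $G$, so $\fh:=\R X\oplus\operatorname{Lie}(T)$ is a Cartan subalgebra.

In each case there are $\D$-linear maps $\phi_i:E_1\to E_i$, $i=2,3$, and isomorphisms $\iota_{\pm}:E_1\to E_{\pm}$ with
$$\langle\phi_ix,\phi_iy\rangle=\langle\iota_+x,\iota_-y\rangle=-\langle x,y\rangle.$$
Put $w_+(x):=\iota_+x+x+\phi_2x$ and $w_-(x):=\iota_-x+x+\phi_3x$. The subspace $W:=w_+(E_1)\oplus w_-(E_1)$ is totally isotropic. Set $j:=\dim_{\D}E_1$, so that $l=2j$.

Let $g=e^{sX}R$ with $R\in T$. The forms $\langle w_+(x),gw_+(y)\rangle$ and $\langle w_-(x),gw_-(y)\rangle$ are bounded independently of $s$ and $R$. Since $E_2$ and $E_3$ are orthogonal and $T$-invariant,
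\begin{align*}\langle w_+(x),gw_-(y)\rangle&=\langle x,Ry\rangle+e^{-s}\langle\iota_+x,R\iota_-y\rangle,\\ \langle w_-(x),gw_+(y)\rangle&=\langle x,Ry\rangle+e^{s}\langle\iota_-x,R\iota_+y\rangle.\end{align*}
Divide by $e^s$ the rows corresponding to $w_-(E_1)$. Up to an error $O(e^{-s})$, the matrix of $\langle\cdot,g\,\cdot\rangle$ becomes $\left(\begin{smallmatrix}\ast&B\\ C&0\end{smallmatrix}\right)$, where $B$ and $C$ represent $\langle x,Ry\rangle$ and $\langle\iota_-x,R\iota_+y\rangle$. As $T$ is compact, $|\det B|$ and $|\det C|$ are non-zero constants. Hence $|\Phi(g)|e^{-s\dim_{\R}E_1}$ tends to a positive constant as $s\to\infty$, uniformly in $R$.

Let $O$ be the set of $Y\in sX+\operatorname{Lie}(T)$ with $s>s_0$, where $s_0$ is large. Then $J(Y)=e^{s\dim_{\R}E_1}$, and the required bound holds for $n\geq1$. It holds for $n\leq-1$ because $|\Phi(g^{-1})|=|\Phi(g)|$.
\medskip

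\noindent {\em Step 2. The remaining orthogonal groups.} Here $U=U'\oplus U''$, where $U''$ has signature $(3,1)$ or $(1,3)$, and the signature of its orthogonal complement $U'$ was treated in Step 1. Write $U''=(\R e_+\oplus\R e_-)\oplus E_4$, with $e_{\pm}$ isotropic and $E_4$ a definite plane orthogonal to them. Scale $e_+$ so that $w:=e_++e_-+y$ is isotropic for some non-zero $y\in E_4$. If $g$ multiplies $e_{\pm}$ by $e^{\pm s'}$ and rotates $E_4$, then
$$\langle w,gw\rangle=\langle e_+,e_-\rangle(e^{s'}+e^{-s'})+O(1).$$
Add $\R w$ to the subspace constructed in $U'$. Add the infinitesimal generators of these boosts and rotations to the Cartan subalgebra, and define $O$ by $s'>s>s_0$. Both $\Phi$ and $J$ are multiplicative under the orthogonal sum, and both $j$ and $l$ increase by one. The proposition follows.\end{proof}

\begin{proof}[Proof of Theorem \ref{free}] Choose a totally isotropic subspace $W^-$ dual to $W$. Let $Z\in\fg$ act by $1$ on $W$, by $-1$ on $W^{-}$ and by $0$ on $(W\oplus W^-)^{\perp}$. In coordinates, $Z=(1,\ldots,1,0,\ldots,0)$ with $l$ ones. Some element of the Weyl group sends $Z$ to $-Z$; in type $D$ this uses $2l<\dim U$. So $Z$ is admissible. Moreover $x_+=(W,W^{\perp})$, and $f_{x_+}(\tau(g)v_{x_+})$ is a non-zero constant multiple of $\Phi(g)$.

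Let $a=e^{Y_0}$, with $Y_0\in O$ generic, so that $\fz(a)=\fh$. By Lemma \ref{slice}, every element near $a$ is conjugate, by an element near $1$, to some $e^Y$ with $Y\in O$. Since $\fh$ is diagonalizable over $\CC$, we have $\|\tau(e^{nY})\|\leq CJ(Y)^{|n|}$ with $C$ independent of $Y$ and $n$. Together with Proposition \ref{torus}, this gives both inequalities in (\ref{star}). So $\sigma:\mathbb{Z}\to G$, $n\mapsto a^n$, is stably transverse for $Z$.

The simple roots which do not vanish on $Z$ involve only the coordinates of index $l$ and $l+1$. Since $j<l$, they vanish on $\lambda(e^Y)$ for all $Y\in O$. Corollary \ref{criterion} now proves the theorem for all large $r$.

It remains to reach every $r\geq2$ in case (a). Here $\D=\R$ and $(j,l)$ is $(1,2)$, $(2,4)$ or $(3,5)$. For $Y\in O$, the roots $\alpha_i$ with $i>j$ vanish on $\lambda(e^Y)$. If $j\geq2$, so does $\alpha_{j-1}$, because the coordinates of index $j-1$ and $j$ both equal $s$. The remaining roots are the $\alpha_i$ with $i\in I$, where $I=\{1\}$, $\{2\}$ or $\{1,3\}$ respectively.

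The group $L$ induces all of $\GL^{+}(W)$ on $W$. Choose $m_1\in L$ with simple eigenvalues on $W$ such that, in order of decreasing modulus, the $i$-th and $(i+1)$-st form a non-real conjugate pair for each $i\in I$, with no other equalities of moduli. Apply Theorem \ref{combination} to $\mathbb{Z}\ast F_{r-1}=F_r$, with the other $m_i$ arbitrary. For large $t$, the $l$ largest eigenvalues of $\rho_t(b_1)$ are those of $e^tm_1|_W$. Non-real conjugate pairs persist under perturbation, so $\alpha_i(\lambda(\rho(b_1)))=0$ for all $i\in I$ and all $\rho$ near $\rho_t$. Thus a neighbourhood of $\rho_t$ satisfies (i) and (ii), and Lemma \ref{dense} gives (iii) on a smaller open set.\end{proof}

\section{Proof of Theorem \ref{surface}}

Let $\Gamma=\pi_1(S)$, with standard generators $a_1,b_1,a_2,b_2,\ldots$ and relator $\mathcal{R}=[a_1,b_1][a_2,b_2]\cdots$, where $[x,y]=xyx^{-1}y^{-1}$. Let $\mathbf{H}^2$ be the upper half-plane and $\mathcal{A}$ the imaginary axis. Put $\delta(t):=\operatorname{diag}(e^{t/2},e^{-t/2})$. The unit speed geodesics of $\mathbf{H}^2$ are the curves $t\mapsto g\delta(t)\cdot \mathbf{i}$, where $g\in\SL_2(\R)$ and $\mathbf{i}=\sqrt{-1}$.

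\begin{lemma}\label{metric} Let $D\geq10$. There are a Fuchsian representation $\rho_F:\Gamma\to\SL_2(\R)$ with $\rho_F(a_1)=\delta(\ell)$, $0<\ell\leq1$, a homomorphism $\chi:\Gamma\to\R$ with $\chi(a_1)=\ell$ and $\chi(a_2)=\chi(b_2)=0$, and a $1$-Lipschitz function $u:\mathbf{H}^2\to\R$ with $u(\gamma z)=u(z)+\chi(\gamma)$, such that:

\noindent \textup{(1)} distinct $\Gamma$-translates of $\mathcal{A}$ are at distance at least $2D$;\\
\noindent \textup{(2)} $u(z)=\log|z|$ within distance $2$ of $\mathcal{A}$;\\
\noindent \textup{(3)} $u$ is locally $\frac12$-Lipschitz at distance greater than $2$ from $\Gamma\mathcal{A}$.\end{lemma}

\begin{proof} The curve $[a_1,b_1]$ bounds a one-holed torus. Cutting this torus along $a_1$ gives a pair of pants $P$. Take a hyperbolic metric on $S$ in which the geodesics $[a_1,b_1]$ and $a_1$ have lengths $1$ and $\ell$. By the collar lemma, $a_1$ has an embedded collar with metric $dy^2+\ell^2\cosh^2(y)d\theta^2$, where $\theta\in\R/\mathbb{Z}$, $|y|\leq y_{\ell}$ and $\ell\cosh y_{\ell}=1$.

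Let $P_{\ell}$ be the part of $P$ outside the collar. As $\ell\to0$, it converges smoothly to a compact surface, namely a pair of pants with two cusps truncated along horocycles of length $1$. The degrees of $\theta$ on the two corresponding boundary curves of $P_\ell$ cancel. Therefore $\theta$ extends to a map $S\to\R/\mathbb{Z}$ which is constant outside the one-holed torus and $C$-Lipschitz on $P_{\ell}$, with $C$ independent of $\ell$. Let $u$ be $\ell$ times a lift of this map to $\mathbf{H}^2$. Over the collar, $|\nabla u|=1/\cosh y$, which is less than $\frac12$ for $|y|>2$. Choose $\ell$ with $C\ell\leq\frac12$ and $y_{\ell}\geq D$.

Finally, lift the holonomy to $\SL_2(\R)$. After conjugating it and multiplying it by a sign character, we have $\rho_F(a_1)=\delta(\ell)$. Adding a constant to $u$ gives (2).\end{proof}

\begin{proof}[Proof of Theorem \ref{surface}] We build a reducible representation $\rho_0$, show that certain deformations of it are quasi-isometric embeddings, and then show that these deformations fill an open set.
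\medskip

\noindent {\em Step 1. Two linear estimates.} Write $\R^{5,2}=(\R^2\otimes\R^2)\oplus\R^3$, with the form $\det\otimes\det$ on the first summand and the Euclidean form on the second. This defines a homomorphism
$$\Psi:\SL_2(\R)\times\SL_2(\R)\times\SO(3)\to G:=\SO_0(5,2).$$
We abbreviate $\Psi(g):=\Psi(g,1,1)$, $A(s):=\Psi(\delta(s),\delta(s),1)$ and $e_{ij}:=e_i\otimes e_j$. The element $A(s)$ multiplies $e_{11}$ by $e^{s}$ and $e_{22}$ by $e^{-s}$. It fixes pointwise the space $E:=\R e_{12}\oplus\R e_{21}\oplus\R^3$, which has signature $(4,1)$.

The vectors $e_{12},e_{21}$ are isotropic and $\langle e_{12},e_{21}\rangle=-1$. By Witt's theorem there is an orthogonal decomposition $E=\R e_0\oplus E_2\oplus E_3$, with $\langle e_0,e_0\rangle=-1$ and $E_2,E_3$ positive planes, such that $e_{12}=e_0+x_2$ and $e_{21}=e_0+x_3$ for unit vectors $x_i\in E_i$. Let $T:=\SO(E_2)\times\SO(E_3)$. The Lie algebra $\fh$ of $A(\R)T$ is a Cartan subalgebra, and
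\begin{equation}\label{constant}\langle Re_{12},e_{21}\rangle=\langle Re_{21},e_{12}\rangle=-1\qquad\textup{for all } R\in T.\end{equation}

Let $\tau$ be the representation on $\wedge^2\R^7$. We use the Euclidean norm induced by the orthonormal basis consisting of the $e_{ij}$ and the standard basis of $\R^3$. Put $v:=e_{11}\wedge e_{12}$ and let $f$ be the corresponding coordinate form. The map $\tau\Psi(\delta(t),\delta(s),1)$ is diagonal. It multiplies $v$ by $e^t$, and the logarithms of its other eigenvalues are $-t$, $\pm s$, $0$ and $(\pm t\pm s)/2$. So for $|s|\leq t$ and $k\in\SO(3)$,
\begin{equation}\label{first}\big\|e^{-t}\tau\Psi(\delta(t),\delta(s),k)-v\otimes f\big\|\leq e^{-(t-|s|)/2}.\end{equation}

Let $w_0=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$, so that $\tau\Psi(w_0)v=e_{21}\wedge e_{22}$. Consider an element $B=\Psi(w)^{-1}A(\xi)R\,\Psi(w)$, where $R\in T$, and either $w=\pm1$ and $\xi\geq0$, or $w=\pm w_0$ and $\xi\leq0$. By (\ref{constant}), $f(\tau(B)v)=e^{|\xi|}$. Also $\|\tau(B)\|\leq Ke^{|\xi|}$, where $K:=\max_{R\in T}\|\tau(R)\|\geq 1$. Hence there is a small neighbourhood $\mathcal{V}$ of $1$ in $\SL_2(\R)$ such that, for all such $B$ and all $k',k''\in\mathcal{V}$,
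\begin{equation}\label{second}N:=\frac{\tau\big(\Psi(k')^{-1}B\,\Psi(k'')\big)}{2Ke^{|\xi|}}\quad\textup{satisfies}\quad\|N\|\leq1,\quad|f(Nv)|\geq c:=\frac{1}{4K}.\end{equation}

\noindent {\em Step 2. The representation $\rho_0$.} A geodesic segment of length at least $10$ which stays very close to $\mathcal{A}$ is everywhere almost tangent to $\mathcal{A}$. So there is $0<\varepsilon<1$ with the following property. If a segment $z(t)=g\delta(t)\cdot\mathbf{i}$ of length at least $10$ stays within distance $\varepsilon$ of $\mathcal{A}$, then along the whole segment
\begin{equation}\label{frame}g\delta(t)\in\delta(\log|z(t)|)\,w\,\mathcal{V}\end{equation}
for a fixed $w$. Here $w=\pm1$ if $|z(t)|$ increases, and $w=\pm w_0$ if it decreases. By hyperbolicity, there is $C_0$ such that any segment of length greater than $C_0$ within distance $2$ of $\mathcal{A}$ has a subsegment of length $10$ within distance $\varepsilon$ of $\mathcal{A}$.

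The constants $c,\varepsilon,C_0$ do not depend on a metric on $S$. Choose $D\geq10$ with
\begin{equation}\label{D}e^{-(D/4-C_0)/2}\leq c^2/12,\qquad ce^{D/4}\geq2,\end{equation}
and take $\rho_F,\chi,u,\ell$ from Lemma \ref{metric}. Let $\omega:\Gamma\to\SO(3)$ send $a_2$ to $\operatorname{diag}(1,-1,-1)$, $b_2$ to $\operatorname{diag}(-1,1,-1)$, and the other generators to $1$. For $\gamma\in\Gamma$ and $g\in\SL_2(\R)$ define
$$\rho_0(\gamma):=\Psi\big(\rho_F(\gamma),\delta(\chi(\gamma)),\omega(\gamma)\big),\qquad F(g):=\Psi\big(g,\delta(u(g\cdot\mathbf{i})),1\big).$$
Then $\rho_0(a_1)=A(\ell)$ and
\begin{equation}\label{equivariance}\rho_0(\gamma)F(g)=F(\rho_F(\gamma)g)\,\Psi(1,1,\omega(\gamma)).\end{equation}

\begin{claim}\label{stable} There is an open neighbourhood $\mathcal{U}$ of $\rho_0$ in $\Hom(\Gamma,G)$ such that every $\rho\in\mathcal{U}$ with $\rho(a_1)\in A(\R)T$ is a quasi-isometric embedding.\end{claim}

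\begin{proof}[Proof of Claim \ref{stable}] Write $\rho(a_1)=A(\ell')R$ with $R\in T$. If $\mathcal{U}$ is small, then $|\ell'-\ell|\leq\ell/10$. Fix a point $o\in\mathbf{H}^2$ at distance at least $D$ from $\Gamma\mathcal{A}$. Let $Q_0$ be the set of points $z$ within distance $1$ of $\mathcal{A}$ with $0\leq\log|z|\leq\ell$. Fix a compact set $Q\supset Q_0\cup\{o\}$ with $\Gamma Q=\mathbf{H}^2$.

Let $\gamma\in\Gamma$ satisfy $d:=d(o,\gamma o)\geq D$, and let $z(t)=g\delta(t)\cdot\mathbf{i}$, $0\leq t\leq d$, be the geodesic from $o$ to $\gamma o$. A {\em core interval} is a maximal interval, of length at least $10$, on which $z(t)$ stays within distance $\varepsilon$ of one translate of $\mathcal{A}$. By convexity, each translate gives at most one core interval. By Lemma \ref{metric}(1) and the choice of $o$, the complementary intervals have length at least $D/2$. Cut them into {\em ordinary intervals} with lengths in $[D/2,D]$. We get a subdivision $0=t_0<\cdots<t_n=d$ in which no two core intervals are adjacent.

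Choose $\gamma_i\in\Gamma$ with $\gamma_i^{-1}z(t_i)\in Q$, $\gamma_0=1$ and $\gamma_n=\gamma$. At the two ends of a core interval along $\eta\mathcal{A}$, we take $\gamma_i\in\eta\langle a_1\rangle$ with $\gamma_i^{-1}z(t_i)\in Q_0$. The elements $g_i:=\rho_F(\gamma_i)^{-1}g\delta(t_i)$ lie in a fixed compact set, and
$$\rho(\gamma)=F(g_0)M_1\cdots M_nF(g_n)^{-1},\qquad M_i:=F(g_{i-1})^{-1}\rho(\gamma_{i-1}^{-1}\gamma_i)F(g_i).$$
Put $d_i:=t_i-t_{i-1}$.

Suppose that $[t_{i-1},t_i]$ is ordinary. The corresponding segment meets the $2$-neighbourhood of at most one translate of $\mathcal{A}$, and spends time at most $C_0$ in it. So $s:=u(z(t_i))-u(z(t_{i-1}))$ satisfies $|s|\leq d_i/2+C_0$, and $d_i-|s|\geq D/4-C_0$. If $\rho=\rho_0$, then (\ref{equivariance}) gives $M_i=\Psi(\delta(d_i),\delta(s),k)$ for some $k\in\SO(3)$, so (\ref{first}) and (\ref{D}) apply. For ordinary intervals the elements $\gamma_{i-1}^{-1}\gamma_i$ lie in a fixed finite set. Hence we can choose $\mathcal{U}$, independently of $\gamma$, so that for all $\rho\in\mathcal{U}$,
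\begin{equation}\label{ordinary}\big\|e^{-d_i}\tau(M_i)-v\otimes f\big\|\leq c^2/6.\end{equation}

Suppose that $[t_{i-1},t_i]$ is a core interval, so that $\gamma_{i-1}^{-1}\gamma_i=a_1^p$ for some integer $p$. By (\ref{frame}), $g_{i-1}=\delta(r')wk'$ and $g_i=\delta(r'')wk''$, where $k',k''\in\mathcal{V}$, and $r'=u(g_{i-1}\cdot\mathbf{i})$ and $r''=u(g_i\cdot\mathbf{i})$ lie in $[0,\ell]$. Thus $F(g_{i-1})=A(r')\Psi(wk')$ and $F(g_i)=A(r'')\Psi(wk'')$. Therefore
$$M_i=\Psi(wk')^{-1}A(\xi)R^p\,\Psi(wk''),\qquad \xi:=p\ell'+r''-r'.$$
The number $\xi_0:=p\ell+r''-r'$ is the signed length of the projection of the segment to the axis. So $d_i-2\leq|\xi_0|\leq d_i$, and $\xi_0>0$ exactly when $w=\pm1$. Moreover $|\xi-\xi_0|\leq|p|\ell/10\leq(d_i+1)/10$. Since $d_i\geq10$, the number $\xi$ has the sign of $\xi_0$, and $|\xi|\geq d_i/2$. Hence (\ref{second}) applies to $M_i$.

Now use Lemma \ref{product}, with all vectors equal to $v$ and all forms equal to $f$. The maps $A_i$ of that lemma are the normalized maps in (\ref{ordinary}). The maps between them are the identity or the normalized maps in (\ref{second}). By (\ref{D}),
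$$\|\tau(M_1\cdots M_n)\|\geq\frac c2\prod_{\textup{ordinary}}\frac c2e^{d_i}\prod_{\textup{core}}e^{d_i/2}\geq\frac c2e^{d/2}.$$
Since $d=d(o,\gamma o)$ is comparable to $|\gamma|$, the claim follows.\end{proof}

\noindent {\em Step 3. Deforming $\rho_0$.} Modify the homomorphism $\delta\circ\chi$ by sending $a_2$ to a small non-trivial rotation $\varrho$, keeping its values on the other generators. The relation still holds, because $\delta(\chi(b_2))=1$. We obtain $\rho_1\in\mathcal{U}$ with $\rho_1(a_1)=A(\ell)$. The eigenvalues of largest modulus of $\rho_1(a_2)$ are a simple non-real pair. So no representation near $\rho_1$ is $\alpha_1$-Anosov.

Next we move the image of $a_1$. View $\mathcal{R}$ as a map from a power of $G$ to $G$. Suppose that a variable $x$ occurs in a word only in the form $p\,xyx^{-1}q$. Replacing $x$ by $xe^Y$, we find that the right-translated partial derivative is $Y\mapsto\Ad(px)(1-\Ad y)Y$. The Killing-orthogonal complement of its image is $\fz\big((px)y(px)^{-1}\big)$. So for the variables $b_1,b_2,a_2$ of $\mathcal{R}$, at a representation $\rho$, these complements are $\fz(\rho(y_1)),\fz(\rho(y_2)),\fz(\rho(y_3))$. Here $y_1,y_2,y_3$ are the conjugates of $a_1,a_2,b_2$ by $a_1b_1$, $[a_1,b_1]a_2b_2$, $[a_1,b_1]a_2$ respectively. We have
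$$\rho_1(y_1)=\Psi(h_1,\delta(\ell),1),\quad\rho_1(y_2)=\Psi(h_2,\varrho,\omega(a_2)),\quad\rho_1(y_3)=\Psi(h_3,1,\omega(b_2)),$$
where the $h_i=\rho_F(y_i)$ are hyperbolic. The elements $h_1,h_2$ do not commute, because $y_1,y_2$ are independent in homology. Under $\Psi$,
$$\fg=\mathfrak{sl}_2(\R)\oplus\mathfrak{sl}_2(\R)\oplus(\R^2\otimes\R^2\otimes\R^3)\oplus\mathfrak{so}(3).$$
The elements $\rho_1(y_1),\rho_1(y_2)$ have no common non-zero fixed vector in the first two summands. On the third, $\rho_1(y_2)$ has no eigenvalue of modulus $1$. The rotations $\omega(a_2),\omega(b_2)$ have different axes. Consequently
\begin{equation}\label{centralizers}\fz(\rho_1(y_1))\cap\fz(\rho_1(y_2))\subset\mathfrak{so}(3),\qquad\bigcap_{i=1}^3\fz(\rho_1(y_i))=0.\end{equation}
So $\mathcal{R}$ is a submersion at $\rho_1$ in the variables $b_1,a_2,b_2$. By the implicit function theorem, there are representations $\rho_2$ arbitrarily close to $\rho_1$ with $\rho_2(a_1)=A(\ell)R$, where $R\in T$ is generic, so that $\fz(\rho_2(a_1))=\fh$.

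Take such a $\rho_2\in\mathcal{U}$ close to $\rho_1$. By Lemma \ref{slice}, every representation near $\rho_2$ is conjugate to some $\rho\in\mathcal{U}$ with $\rho(a_1)\in A(\R)T$. It is a quasi-isometric embedding by Claim \ref{stable}. It is not $\alpha_2$-Anosov, because the second coordinate of $\lambda(\rho(a_1))$ is zero. Thus a neighbourhood of $\rho_2$ satisfies (i) and (ii).
\medskip

\noindent {\em Step 4. Zariski density.} We claim that $\fz(\rho_2(y_1))\cap\fz(\rho_2(y_2))=0$ if $\rho_2$ is close enough to $\rho_1$. Note that $\fz(\rho_2(y_1))=\Ad(\rho_2(a_1b_1))\fh$. If the claim fails, then by letting $\rho_2\to\rho_1$ and using (\ref{centralizers}), we get a non-zero vector in $\Ad(\rho_1(a_1b_1))\fh\cap\mathfrak{so}(3)$. Since $\rho_1(\Gamma)$ normalizes $\mathfrak{so}(3)$, this gives $\fh\cap\mathfrak{so}(3)\neq0$. But $\mathfrak{so}(3)$ annihilates $e_{11},e_{12},e_{21}$, and no non-zero element of $\fh$ does.

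So $\mathcal{R}$ is a submersion near $\rho_2$ in the variables $b_1,b_2$ alone. Hence the map $\rho\mapsto(\rho(a_1),\rho(a_2))$ is open on a neighbourhood of $\rho_2$ in $\Hom(\Gamma,G)$. Lemma \ref{dense} gives (iii) on a smaller open set.\end{proof}

\section{Proof of Theorems \ref{isom} and \ref{linear}}

\begin{proof}[Proof of Theorem \ref{isom}] We apply Corollary \ref{criterion}, with $H=\mathbb{Z}$, to a linear group $G$ whose identity component has symmetric space $\mathsf{X}$. This suffices, because $G\to\operatorname{Isom}(\mathsf{X})$ is a local isomorphism and so induces an open map on representations of $F_r$.

In each case below, $G$ is generated by $G^{\circ}$ and an involution $\nu\in\GL(U)$ normalizing $G^{\circ}$. The algebra $\fz(\nu)$ is the Lie algebra of a group $G'$ from Theorem \ref{free}, whose standard module we call $M$.
\smallskip

\noindent (1) $G^{\circ}=\SL_m(\D)$, and $G'=\SO_0(p,q)$, $\SU(p,q)$ or $\Symp(p,q)$ with $p+q=m$. Here $U=M\oplus M$, and $g$ acts by $(g,(g^{\ast})^{-1})$, where $g^\ast$ is the adjoint for the Hermitian form. The involution $\nu$ exchanges the two summands.\\
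\noindent (2) $G^{\circ}=\SO_m(\CC)$ or $\Symp_{2n}(\CC)$, and $G'=\SO_0(p,q)$ or $\Symp_{2n}(\R)$. Here $U=M\oplus iM$ and $\nu$ is complex conjugation.\\
\noindent (3) $G^{\circ}=\SO_0(p+1,2)$ or $\SO_0(p,3)$, and $G'=\SO_0(p,2)$, with $p\geq5$ odd. Here $U=M\oplus\R$ and $\nu$ is the reflection in $M$.
\smallskip

Every $m\geq9$ equals $p+q$ for some $\SO_0(p,q)$ in Theorem \ref{free}. By the classification, Theorem \ref{free} and (1)--(3) together cover all but finitely many simple real Lie algebras of real rank at least $2$.

Take $\fh,O,W,Z,\Phi,J$ from Section \ref{classical}, applied to $G'$. As a $G'$-module, $U$ is the sum of $d\in\{1,2\}$ copies of $M$ and a trivial module. So $Z$ is admissible for $G$, and $U_+=W^d$. Choose a generic $Y_0\in O$, so that $\fz(e^{2Y_0})$ is the centralizer of $\fh$ in $\fg$, and put $a:=\nu e^{Y_0}$. An element of $\fz(a)$ is fixed by $a^2=e^{2Y_0}$. It therefore centralizes $\fh$, and so is fixed by $\nu$. Hence $\fz(a)=\fh$. By Lemma \ref{slice}, the elements near $a$ are conjugate, by elements near $1$, to elements $a'=\nu e^Y$ with $Y\in O$.

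Since $\nu$ commutes with $Z$, we have $\tau(\nu)v_{x_+}=\pm v_{x_+}$. So $|f_{x_+}(\tau(a'^n)v_{x_+})|$ is a positive constant multiple of $|\Phi(e^{nY})|^d$, while $\|\tau(a'^n)\|\leq CJ(Y)^{d|n|}$. By Proposition \ref{torus}, $n\mapsto a^n$ is stably transverse. The simple roots of $G^{\circ}$ not vanishing on $Z$ involve only the coordinates of index $l$ and $l+1$, and in case (1) also $m-l$ and $m-l+1$. These coordinates of $\lambda(a'^2)=\lambda(e^{2Y})$ are zero. So Corollary \ref{criterion} applies.

For $\SL_m(\CC)$ a direct choice covers all $m\geq3$. Let $G$ be generated by $\SL_m(\CC)$ and complex conjugation, acting on $U=\CC^m$. Let $\zeta=e^{i\pi/4}$ and
$$a(z_1,\ldots,z_m):=(s\zeta\bar z_2,\,-s\bar\zeta\bar z_1,\,s_3\bar z_3,\ldots,s_m\bar z_m),$$
where $s>s_3>\cdots>s_m>0$ and $s^2s_3\cdots s_m=1$. Then $a^2=\operatorname{diag}(-is^2,is^2,s_3^2,\ldots,s_m^2)$ has distinct eigenvalues. So $\fz(a)$ consists of the traceless matrices $\operatorname{diag}(y,\bar y,y_3,\ldots,y_m)$ with $y_3,\ldots,y_m$ real. By Lemma \ref{slice}, the elements near $a$ are conjugate, by elements near $1$, to elements $a'$ given by the same formula with nearby parameters $s,s_i>0$ and $|\zeta|=1$.

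Let $w=e_1+e_2+e_m$ and $\varphi(z)=z_1-z_m$. Choose an admissible $Z$ with $x_+=(\CC w,\ker\varphi)$. For $n\neq0$,
$$|\varphi(a'^nw)|\geq|s^n-s_m^n|\geq(1-s_m/s)\|a'^n\|.$$
Now $|f_{x_+}(\tau(g)v_{x_+})|$ is proportional to $|\varphi(gw)|^2$, and $\|\tau(g)\|\leq\|g\|^2$. As $s>1>s_m$, both inequalities in (\ref{star}) hold. The simple roots not vanishing on $Z$ are $\alpha_1$ and $\alpha_{m-1}$. They vanish on $\lambda(a'^2)$ and $\lambda(a'^{-2})$ respectively, so Corollary \ref{criterion} applies again.\end{proof}

\begin{proof}[Proof of Theorem \ref{linear}] Here, as in \cite{T24}, we use a locally rigid block diagonal representation of a lattice. By Kapovich \cite{Kap} (see also Scannell \cite{Sca}), infinitely many closed hyperbolic Dehn fillings of the figure-eight knot have a fundamental group $\Delta$ with $H^1(\Delta,\R^{3,1})=0$. Choose one with non-zero slope, so that $H^1(\Delta,\R)=0$, and lift $\Delta$ to $\SL_2(\CC)$. Since $\Delta$ is cocompact, Raghunathan's theorem \cite{Rag} gives $H^1(\Delta,\operatorname{Sym}^n\CC^2)=0$ for $n\geq1$.

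Write $U=\K^m$ as $\CC^2\oplus\CC^2\oplus\CC^2\oplus U'$, which is possible by the bounds on $m$. Define $\sigma:\Delta\to G:=\SL_m(\K)$ by
$$\sigma(h):=\operatorname{diag}(h,\bar h,h,\operatorname{id}_{U'}).$$
Each irreducible summand of the $\Delta$-module $\fg\otimes_{\R}\CC$ is, up to complex conjugation, one of $\CC$, $\CC^2$, $\operatorname{Sym}^2\CC^2$ and $\CC^2\otimes\overline{\CC^2}\simeq\R^{3,1}\otimes\CC$. Hence $H^1(\Delta,\fg)=0$. By Weil's theorem \cite{Weil}, the representations near $\sigma$ are conjugates of $\sigma$ by elements near $1$.

Let $W:=\{(x,w_0x):x\in\CC^2\}$, inside the first two summands, where $w_0=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. Let $Z$ act by $1$ on $W$, by $-1$ on the first summand, and by $0$ on the last two summands. It is admissible, with $k=4$. Let $h\in\Delta\smallsetminus\{1\}$ have singular values $s\geq s^{-1}$. The map $U_+\to U/(U_+\oplus U_0)$ induced by $\sigma(h)$ is identified with $\bar hw_0-w_0h$. Since $w_0hw_0^{-1}=(h^{t})^{-1}$, its complex determinant is
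$$\det(h^t\bar h-1)=-(s-s^{-1})^2.$$
So $|f_{x_+}(\tau\sigma(h)v_{x_+})|$ is a positive constant multiple of $(s-s^{-1})^4$, whereas $\|\tau\sigma(h)\|=s^4$. As $\Delta$ is a torsion-free uniform lattice, $s$ is bounded away from $1$ and grows exponentially with $|h|$. Thus $\sigma$ is stably transverse.

The simple roots not vanishing on $Z$ are $\alpha_2,\alpha_{m-2}$ if $\K=\CC$, and $\alpha_4,\alpha_{m-4}$ if $\K=\R$. The singular values $s^{\pm1}$ of $\sigma(h)$ have multiplicity $3$ in the first case and $6$ in the second. So no conjugate of $\sigma$ is Anosov for these roots, and Corollary \ref{criterion} completes the proof.\end{proof}

\appendix
\section{Nearby conjugates and Zariski dense deformations}

We record the two standard facts used above.

\begin{lemma}\label{slice} Let $a\in G$ be such that $\Ad(a)$ is semisimple. Every element sufficiently close to $a$ has the form $g\,ae^{Y}g^{-1}$, with $g\in G^{\circ}$ close to $1$ and $Y\in\fz(a)$ close to $0$.\end{lemma}

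\begin{proof} The left-translated derivative of $(g,Y)\mapsto gae^Yg^{-1}$ at $(1,0)$ has image $(\Ad(a)^{-1}-1)\fg+\fz(a)=\fg$. So this map is a submersion there.\end{proof}

\begin{lemma}\label{dense} Let $G$ be linear, and let $\Omega\subset\Hom(\Gamma,G)$ be a non-empty open set of faithful representations of a torsion-free group $\Gamma$. Suppose that, for some $\gamma_1,\gamma_2\in\Gamma$, the map $\rho\mapsto(\rho(\gamma_1),\rho(\gamma_2))$ is an open map from $\Omega$ to $G^{\circ}\times G^{\circ}$. Then some non-empty open subset of $\Omega$ consists of Zariski dense representations which are not locally rigid.\end{lemma}

The hypothesis holds, in particular, when $\gamma_1,\gamma_2$ generate a free factor of rank two which is sent into $G^{\circ}$.

\begin{proof} Let $\mathcal{P}$ be the set of pairs $(g_1,g_2)\in G^{\circ}\times G^{\circ}$ such that $\Ad\langle g_1,g_2\rangle$ and $\Ad(G^{\circ})$ have the same linear span in $\operatorname{End}(\fg)$. Its complement is the common zero set of a family of analytic functions. It is non-empty, because a connected semisimple Lie group has a dense subgroup generated by two elements \cite{Kur}. So $\mathcal{P}$ is open and dense.

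Let $\rho$ belong to the preimage of $\mathcal{P}$ in $\Omega$. The Zariski closure of the infinite group $\rho(\langle\gamma_1,\gamma_2\rangle)$ has a non-zero Lie algebra. This algebra is invariant under $\Ad(G^{\circ})$, so it equals $\fg$. Finally, the conjugation invariant function $g\mapsto\operatorname{tr}\Ad(g)$ is not constant on any non-empty open subset of $G^{\circ}$. Hence $\rho$ is not locally rigid.\end{proof}

\end{document}
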